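\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\di}{\,\mathrm d}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\title{Lipschitz regularity of bounded minimizers of anisotropic\\
functionals with H\"older coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that bounded solutions of the anisotropic $p$-Laplace equation
$\sum_i\partial_i(a_i|\partial_iu|^{p_i-2}\partial_iu)=f$, with positive
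H\"older coefficients and bounded right-hand side, are locally Lipschitz
for all exponents $p_i\in(1,\infty)$. This is a case of a gradient bound
for bounded almost minimizers of $\int F(x,\nabla u)$, where $F$ is
doubling and $F^{1/s}$ is convex in the gradient for some $s>1$. We assume
no differentiability, strict convexity or isotropy of $F$. The dependence
on $x$ is governed by a H\"older condition whose exponent threshold is
optimal. The main tool is a De Giorgi iteration that differentiates the
energy density only along the flow lines of the stress.
\end{abstract}

\noindent\textbf{Keywords.} Anisotropic $p$-Laplacian; orthotropic
functionals; nonstandard growth; Lipschitz regularity; Schauder theory.

\smallskip
\noindent\textbf{2020 Mathematics Subject Classification.}
49N60, 35J70, 35J75, 35B65.

\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

The equation
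\begin{equation}\label{eq:model}
 \sum_{i=1}^n\partial_i\bigl(a_i(x)|\partial_iu|^{p_i-2}\partial_iu\bigr)=f,
 \qquad 1<p_1\le\dots\le p_n<\infty,
\end{equation}
is the basic model of a diffusion that follows a different power law in
each direction. Its ellipticity degenerates or blows up whenever a single
partial derivative vanishes, however large the full gradient is.
Giaquinta \cite{Gia} and Marcellini \cite{Mar} found unbounded solutions
when the exponents are far apart. The regularity problem is therefore posed
for bounded solutions; see \cite{FS} for conditions that imply boundedness.

For constant coefficients and $f=0$, Ural'tseva--Urdaletova \cite{UU}
bounded the gradient when $p_1\ge4$ and $p_n<2p_1$. Equal exponents were
treated by Demengel \cite{Dem} and by Bousquet--Brasco--Leone--Verde
\cite{BBLV}. Bousquet--Brasco \cite{BB} proved that bounded solutions are
locally Lipschitz whenever $p_1\ge2$, and Bousquet--Brasco--Leone
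\cite{BBL} did so whenever $p_n\le2$. These two theorems leave out the
mixed range $p_1<2<p_n$. Their proofs differentiate the equation, which is
not possible when the coefficients are only H\"older continuous.

For H\"older coefficients there is a well developed theory of nonuniformly
elliptic problems. Colombo--Mingione \cite{CM} treated bounded minimizers of
the double phase integrand $|\xi|^p+a(x)|\xi|^q$, with $a\in C^{0,\alpha}$
and $q\le p+\alpha$. H\"ast\"o--Ok \cite{HO} covered integrands that are
isotropic up to constants. De Filippis--Mingione \cite{DM1,DM2} established
Schauder estimates under $(p,q)$-ellipticity, up to the sharp bound
$q/p<1+\alpha/n$. All these works need a lower bound for the convexity of
the integrand in every direction, in terms of $|\xi|$. So does the
Lipschitz estimate of Fonseca--Fusco \cite{FF} for nondifferentiable
integrands. No such bound holds for \eqref{eq:model} once $p_n>2$.

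The problem considered here is the following: \emph{Is every bounded
solution of \eqref{eq:model} locally Lipschitz, for arbitrary exponents and
H\"older coefficients?} We answer it affirmatively. The proof does not use
the separation of variables in \eqref{eq:model}, and it applies to a wide
class of convex integrands.

\subsection{Main result}

Let $\Omega\subset\R^n$ be open, $n\ge2$, and let
$F:\Omega\times\R^n\to(0,\infty)$. Write
\[
 \mu_x(\rho):=\max_{|\xi|\le\rho}F(x,\xi).
\]
Fix $s>1$, $\Lambda\ge2$, $H\ge0$, $\alpha\in(0,1]$ and
$\beta\in[0,\alpha]$. We assume, for all $x,y\in\Omega$ and $\xi\in\R^n$:
\begin{itemize}
\item[(F1)] $F(x,\cdot)^{1/s}$ is convex;
\item[(F2)] $F(x,t\xi)\le\Lambda F(x,\xi)$ for $|t|\le2$,\quad
 $F(x,0)\le\Lambda$,\quad and\quad $1+|\xi|\le\Lambda F(x,\xi)$;
\item[(F3)] if $\rho\ge1$ and $F(y,\xi)\le\mu_y(\rho)$, then
 $|F(x,\xi)-F(y,\xi)|\le H|x-y|^\alpha\rho^\beta\mu_y(\rho)$.
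\end{itemize}
Such an $F$ is continuous. Condition (F3) holds with $\beta=0$ if
$|F(x,\xi)-F(y,\xi)|\le H|x-y|^\alpha F(y,\xi)$. Positivity of $F$ is a
convention, since adding a constant does not change the minimizers.

\begin{definition}
A function $u\in W^{1,1}_\loc(\Omega)$ with
$F(\cdot,\nabla u)\in L^1_\loc(\Omega)$ is an \emph{almost minimizer} if,
for every compactly supported $\varphi\in W^{1,1}(\Omega)$,
\[
 \int_{\{\varphi\ne0\}}F(x,\nabla u)\di x
 \le\bigl(1+H(\operatorname{diam}\operatorname{supp}\varphi)^\alpha\bigr)
 \int_{\{\varphi\ne0\}}F(x,\nabla u+\nabla\varphi)\di x .
\]
\end{definition}

Every local minimizer is an almost minimizer. Throughout, $\osc$ denotes
the essential oscillation.

\begin{theorem}\label{thm:main}
Assume {\rm(F1)--(F3)} with $\beta<\alpha$. Let $u$ be an almost minimizer,
let $B_R(x_*)\Subset\Omega$, and suppose that
$M:=\osc_{B_R(x_*)}u<\infty$. Then, for almost every $x\in B_{R/2}(x_*)$,
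\begin{equation}\label{eq:main}
 F(x,\nabla u(x))\le
 C\,\mu_x\Bigl(1+\frac MR+M^{\alpha/(\alpha-\beta)}\Bigr),
\end{equation}
where $C=C(n,s,\Lambda,H,\alpha,\beta)$. In particular, locally bounded
almost minimizers are locally Lipschitz.

If $\beta=\alpha$, there is $M_0=M_0(n,s,\Lambda,H,\alpha)>0$ such that
\eqref{eq:main} holds, without the term $M^{\alpha/(\alpha-\beta)}$,
whenever $M\le M_0$. In this case continuous almost minimizers are locally
Lipschitz.
\end{theorem}

\begin{corollary}\label{cor:model}
Let $f\in L^\infty_\loc(\Omega)$. Every locally bounded local minimizer of
$\int(F(x,\nabla u)+fu)\di x$ is locally Lipschitz in each of the following
cases.
\begin{itemize}
\item[\rm(a)] $F=\sum_ia_i(x)|\xi_i|^{p_i(x)}$, where $a_i>0$ and $p_i>1$
 are locally H\"older continuous.
\item[\rm(b)] $F=\sum_ia_i(x)(|\xi_i|-\delta_i)_+^{p_i}$, with $a_i$ as in
 {\rm(a)} and constants $p_i>1$, $\delta_i\ge0$.
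\item[\rm(c)] $F=\|\xi\|_x^p$, where $p>1$ and the $\|\cdot\|_x$ are
 arbitrary norms such that $x\mapsto\|\xi\|_x$ is locally H\"older
 continuous, uniformly for $|\xi|=1$.
\item[\rm(d)] $F=N_1(\xi)^p+a(x)N_2(\xi)^{\bar p}$, where $N_1,N_2$ are
 arbitrary norms, $0\le a\in C^{0,\alpha}_\loc$, and
 $1<p\le\bar p<p+\alpha$.
\end{itemize}
In particular, let $u\in L^\infty_\loc$ with $\partial_iu\in L^{p_i}_\loc$
be a weak solution of \eqref{eq:model}, with $a_i$ as in {\rm(a)}. Then $u$
is locally Lipschitz.
\end{corollary}

We are not aware of an earlier proof of the last assertion without a
restriction on the exponents. Case (a) also allows variable exponents.
Integrands of type (b) come from congested transport \cite{BC}.

The following examples delimit Theorem~\ref{thm:main}. Boundedness of $u$
cannot be omitted, by \cite{Gia,Mar}. The range $\beta>\alpha$ is excluded
by the double phase examples of Esposito--Leonetti--Mingione \cite{ELM} and
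Fonseca--Mal\'y--Mingione \cite{FMM}, for which $\beta=q-p$. One cannot take
$s=1$: if $a=1+|x_1|^\alpha$ and $F=a\sqrt{1+|\xi|^2}$, then the function
$u=u(x_1)$ with $u'=(a^2-1)^{-1/2}$ has constant stress, so it is a locally
bounded minimizer, and it is not Lipschitz. Finally, the gradient need not
be continuous: for $F=1+\max_i\xi_i^2$, every function $x_1+g(x_2)$ with
$|g'|\le1$ is a minimizer.

\subsection{Strategy of the proof}

We first rescale so that a high sublevel set of $F(x_0,\cdot)$ becomes
comparable to a ball. This is an affine form of intrinsic scaling
\cite{DiB}, and it removes all dependence on the shape of the integrand.

We then compare $u$ with a solution $h$ of an autonomous equation. Without
strict convexity, the energy gap between them says nothing about
$\nabla u-\nabla h$. By (F1) it still controls the difference of the square
roots of the two energy densities. Here we use a technique of Han--Wang
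\cite{HW}. For maps from $\mathrm{RCD}$ spaces to $\mathrm{CAT}(0)$ spaces,
they test with the midpoint of a map and its replacement, compare only the
sizes of the two gradients, and sum the errors over dyadic scales. Their
summation relies on averages built from the Green function of a fixed linear
operator, which we do not have. We instead raise a truncation level at each
scale, as in Kilpel\"ainen--Mal\'y \cite{KM}; see also \cite{DM1}.

The summation requires an estimate for $L=\Phi(\nabla h)$, where $\Phi$ is
the autonomous integrand, of the form
\[
 \sup L\le k+C\,|\{L>k\}|^{1/(2n+1)}.
\]
The coefficient of $k$ must be exactly one, and $C$ must not depend on
ellipticity. This is Theorem~\ref{thm:auto}. Let $\sigma=D\Phi(\nabla h)$ be
the stress. Bochner's identity controls $\sigma\cdot\nabla L$, and we use no
other derivative of $L$. The missing directions come from the fact that
$\nabla h$ is a gradient. If $L$ stays above $k$ along an arc of a flow line
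of $\sigma$, then $h$ rises too fast between its endpoints. It then rises
too fast along all nearby parallel segments, so $\{L>k\}$ has definite
volume. This replaces the Sobolev inequality in De Giorgi's iteration.

\section{Preliminaries}

We write $B_r=B_r(0)$. A constant $C$ may change from line to line.

\subsection{Admissible integrands}

A function $\Phi:\R^n\to(0,\infty)$ is \emph{admissible with constant
$\Lambda\ge2$} if $\Phi^{1/s}$ is convex, $\Phi(\xi)\to\infty$ as
$|\xi|\to\infty$, and $\Phi(t\xi)\le\Lambda\Phi(\xi)$ for $|t|\le2$. This
class is preserved by positive multiples and by invertible linear changes of
variable. We call $\Phi$ \emph{normalized with constant $\Lambda$} if, in
addition,
\[
 \Phi\le\Lambda\ \text{ on }\overline B_1,\qquad
 |\xi|\le\Lambda(1+\Phi(\xi))\ \text{ on }\R^n.
\]
With $q:=\log_2\Lambda\ge1$, an admissible $\Phi$ is convex and satisfies
\begin{equation}\label{eq:doubling}
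 \Phi(\xi+\zeta)\le\tfrac\Lambda2\bigl(\Phi(\xi)+\Phi(\zeta)\bigr),\qquad
 \max_{\overline B_{\tau\rho}}\Phi\le\Lambda\tau^q\max_{\overline B_\rho}\Phi
 \quad(\tau\ge1).
\end{equation}
It also satisfies
\begin{equation}\label{eq:mid}
 \Phi\Bigl(\frac{\xi+\zeta}2\Bigr)\le\frac{\Phi(\xi)+\Phi(\zeta)}2
 -c_s\bigl(\Phi(\xi)^{1/2}-\Phi(\zeta)^{1/2}\bigr)^2,\qquad c_s>0.
\end{equation}
Indeed, convexity of $\Phi^{1/s}$ reduces \eqref{eq:mid} to
$\frac{a^s+b^s}2-(\frac{a+b}2)^s\ge c_s(a^{s/2}-b^{s/2})^2$ for $a,b\ge0$.
Both sides are homogeneous of degree $s$, are positive for $a\ne b$, and
vanish exactly to second order at $a=b>0$.

\begin{lemma}\label{lem:john}
Let $\Phi$ be admissible with constant $\Lambda$, let $k\ge2\Phi(0)$, and
put $R_0=2\sqrt n\Lambda$. There is an invertible matrix $A$ with
\[
 A\overline B_1\subset\{\Phi\le k\}\subset A\overline B_{R_0}.
\]
The integrand $\Phi(A\,\cdot)/k$ is normalized with constant $2R_0$. If
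$\overline B_\rho\subset\{\Phi\le k\}$, then $\|A^{-1}\|\le R_0/\rho$.
\end{lemma}

\begin{proof}
The set $K=\{\Phi\le k\}$ is a convex body with $0$ in its interior. For
$\xi\in K$, convexity gives
$\Phi(-\xi/2\Lambda)\le\Phi(-\xi)/2\Lambda+\Phi(0)\le k$. Hence
$K\subset2\Lambda(K\cap-K)$. John's theorem \cite{John} provides $A$ with
$A\overline B_1\subset K\cap-K\subset A\overline B_{\sqrt n}$. This gives
the inclusions, and with them the bound on $A^{-1}$. The convex function
$\Phi(A\,\cdot)/k$ is at most $1/2$ at the origin and at least $1$ on
$\partial B_{R_0}$. It is therefore at least $|\zeta|/2R_0$ for
$|\zeta|\ge R_0$.
\end{proof}

We call $\Phi$ \emph{regular} if $\Phi\in C^\infty(\R^n)$ and $D^2\Phi>0$
everywhere. Let $J_\delta$ be a standard even mollifier supported in
$B_\delta$.

\begin{lemma}\label{lem:smooth}
Let $\Phi_0$ be normalized with constant $\Lambda$ and let $0<\delta\le1$.
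There is a regular $\Phi$, normalized with constant $2\Lambda$, such that
$\Phi_0\le\Phi\le(1+\delta)\Phi_0$.
\end{lemma}

\begin{proof}
Put $G=\Phi_0^{1/s}$ and $G_\eps=J_\eps*G+\eps\sqrt{1+|\xi|^2}$, with
$0<\eps<1$. With constants depending on $\Phi_0$, we have
$1+|\xi|\le CG(\xi)$, and $G(\xi+\zeta)\le CG(\xi)$ for $|\zeta|\le1$ by
\eqref{eq:doubling}. Convexity then gives
$G(\xi+\eps\zeta)\le(1+C\eps)G(\xi)$. Together with Jensen's inequality,
this shows $G\le G_\eps\le(1+C\eps)G$. Take $\Phi=G_\eps^s$ with $\eps$
small.
\end{proof}

We recall two classical facts. The first is the Hilbert--Haar theorem
\cite[Chapter~1]{Giusti}, combined with the De Giorgi--Nash and Schauder
theorems \cite{GT}. Let $\Phi$ be convex and regular, $1/2\le r\le1$, and
$w\in C^\infty(\overline B_r)$. Then $\int_{B_r}\Phi(\nabla h)$ has a
minimizer among Lipschitz functions equal to $w$ on $\partial B_r$. It is
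smooth in $B_r$, and
\begin{equation}\label{eq:haar}
 \dv D\Phi(\nabla h)=0,\qquad \osc h\le\osc w,\qquad
 \|\nabla h\|_\infty\le C(n)\bigl(\|\nabla w\|_\infty+\|D^2w\|_\infty\bigr).
\end{equation}
The second is \cite[Lemma~7.1]{Giusti}. If $Y_i\ge0$, $D,a>0$ and $b>1$,
then
\begin{equation}\label{eq:fast}
 Y_{i+1}\le Db^iY_i^{1+a}\ \text{ for all }i,\quad
 Y_0\le D^{-1/a}b^{-1/a^2}
 \quad\Longrightarrow\quad Y_i\to0.
\end{equation}

\subsection{Almost minimizers at unit scale}

In this subsection and in Sections~\ref{sec:comp}--\ref{sec:iter}, we fix
$\Lambda\ge2$ and an exponent $Q\ge1$.

\begin{definition}
Let $0<\omega\le1$. An \emph{$\omega$-pair} $(\Psi,v)$ consists of a
continuous function $\Psi$ on $B_1\times\R^n$ and a bounded
$v\in W^{1,1}(B_1)$ with the following properties. Each $\Psi(y,\cdot)$ is
normalized with constant $\Lambda$, and
\begin{equation}\label{eq:cont}
 |\Psi(y,\zeta)-\Psi(0,\zeta)|\le\omega(1+|\zeta|)^Q.
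\end{equation}
The function $\ell:=\Psi(\cdot,\nabla v)^{1/2}$ lies in $L^2(B_1)$, and for
every compactly supported $\varphi\in W^{1,1}(B_1)$,
\begin{equation}\label{eq:am}
 \int_{\{\varphi\ne0\}}\ell^2\le(1+\omega)
 \int_{\{\varphi\ne0\}}\Psi(y,\nabla v+\nabla\varphi).
\end{equation}
\end{definition}

Set $m(\lambda)=\sup\{\Psi(y,\zeta):y\in B_1,\ |\zeta|\le\lambda\}$ and
$U(t,r)=\{v>t\}\cap B_r$.

\begin{lemma}\label{lem:cacc}
Let $(\Psi,v)$ be an $\omega$-pair, let $\Theta>0$ satisfy
$\osc v\le\Theta$, and let $t\ge\operatorname{ess\,inf}v-\Theta$. For
$1/2\le r'<r\le1$,
\[
 \int_{U(t,r')}\ell^2\le C(\Lambda)\,m(\Theta)\,(r-r')^{-q}|U(t,r)|.
\]
\end{lemma}

\begin{proof}
Let $r'\le a<b\le r$. Choose $\eta\in C_c^\infty(B_b)$ with $0\le\eta\le1$,
$\eta=1$ on $B_a$ and $|\nabla\eta|\le2/(b-a)$. Take
$\varphi=-\eta(v-t)_+$ in \eqref{eq:am}. On $\{\varphi\ne0\}$ we have
$\nabla v+\nabla\varphi=(1-\eta)\nabla v-(v-t)\nabla\eta$ and
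$0<v-t\le2\Theta$. Writing $g(a)=\int_{U(t,a)}\ell^2$ and using
\eqref{eq:doubling}, we obtain
\[
 g(a)\le\Lambda^2\bigl(g(b)-g(a)\bigr)+Cm(\Theta)(b-a)^{-q}|U(t,r)|.
\]
Add $\Lambda^2g(a)$ to both sides, divide by $1+\Lambda^2$, and apply the
iteration lemma \cite[Lemma~6.1]{Giusti}.
\end{proof}

The next lemma keeps the oscillation from growing during the iteration. It
is essential that $C_0$ does not depend on $\Theta$.

\begin{lemma}\label{lem:osc}
There is $C_0=C_0(n,\Lambda)\ge1$ with the following property. For every
$\Theta\ge1$ there is $\eps_0=\eps_0(n,\Lambda,\Theta)>0$ such that, if
$(\Psi,v)$ is an $\omega$-pair with
\[
 \osc_{B_1}v\le\Theta,\qquad\int_{B_1}(\ell-2)_+^2\le\eps_0,
\]
then $\osc_{B_{1/2}}v\le C_0$.
\end{lemma}

\begin{proof}
Normalization gives $|\nabla v|\le9\Lambda+2\Lambda(\ell-2)_+^2$. Let
$\bar v$ be the mean of $v$ on $B_1$. By \cite[Lemma~7.16]{GT},
\[
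 |v(y)-\bar v|\le C(n)\int_{B_1}|y-y'|^{1-n}|\nabla v(y')|\di y'
 \le C_1+I(y)
\]
almost everywhere, where $C_1=C_1(n,\Lambda)$, $I\ge0$ and
$\int_{B_1}I\le C\eps_0$. Put $t_i=\bar v+C_1+2-2^{-i}$,
$r_i=\frac12+2^{-i-1}$ and $Y_i=|U(t_i,r_i)|$. Then $Y_0\le C\eps_0$.
Apply the Sobolev embedding of $W^{1,1}(B_{r_{i+1}})$ to $(v-t_i)_+$, and
then Lemma~\ref{lem:cacc}:
\[
 2^{-i-1}Y_{i+1}^{(n-1)/n}\le C\int_{U(t_i,r_{i+1})}(\Theta+|\nabla v|)
 \le C(n,\Lambda,\Theta)\,2^{iq}Y_i.
\]
If $\eps_0$ is small, \eqref{eq:fast} gives $Y_i\to0$, so
$v\le\bar v+C_1+2$ in $B_{1/2}$. The same argument applies to the pair
$(\Psi(y,-\zeta),-v)$. We may take $C_0=2C_1+4$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Comparison with a replacement}\label{sec:comp}

Condition \eqref{eq:cont} is useful only for gradients below a negative
power of $\omega$. We therefore mollify $v$ before replacing it, as in
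proofs of the absence of the Lavrentiev phenomenon \cite{ELM}. Set
\[
 \gamma:=\frac1{(2Q+3)(q+1)}.
\]

\begin{proposition}\label{prop:comp}
Let $\Theta\ge1$, and let $(\Psi,v)$ be an $\omega$-pair with
\[
 \omega^\gamma\le\tfrac1{16},\qquad\osc v\le\Theta,\qquad
 \int_{B_1}(\ell-2)_+^2\le1.
\]
There are a regular $\Phi$, normalized with constant $2\Lambda$, and a
smooth solution $h$ of $\dv D\Phi(\nabla h)=0$ in $B_{1/2}$, such that
$\osc h\le\Theta$ and
\[
 \int_{B_{1/2}}\bigl(\ell-\Phi(\nabla h)^{1/2}\bigr)^2\le C\omega^\gamma,
 \qquad C=C(n,s,\Lambda,Q,\Theta).
\]
\end{proposition}

\begin{proof}
Put $\tau=\omega^\gamma$ and $\delta=\tau^{q+1}$, so that
$\omega=\delta^{2Q+3}$ and $\delta\le\tau$. The hypotheses give
$\int_{B_1}(\ell^2+|\nabla v|)\le C$. By Fubini's theorem there is
$r\in[1/2,5/8]$ with
\begin{equation}\label{eq:shell}
 \int_{B_{r+2\tau}\setminus B_{r-\tau}}\ell^2\le C\tau.
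\end{equation}
Let $\Phi_0=\Psi(0,\cdot)$, and let $\Phi$ be given by
Lemma~\ref{lem:smooth}. Set $w=J_\delta*v$ on $\overline B_{3/4}$, and let
$h$ be the Hilbert--Haar minimizer for $\Phi$ in $B_r$ with boundary values
$w$. By \eqref{eq:haar}, $\osc h\le\Theta$, and both $|\nabla w|$ and
$|\nabla h|$ are at most $P:=C\delta^{-2}$. By \eqref{eq:cont},
\begin{equation}\label{eq:e}
 |\Psi(y,\zeta)-\Phi_0(\zeta)|\le e:=C\delta^3
 \qquad\text{for }|\zeta|\le P+1.
\end{equation}

\medskip\noindent\textbf{The energy of $w$.}
Fix $y\in B_{3/4}$, put $\xi=\nabla w(y)$, and let $\pi$ be a subgradient of
$\Phi_0$ at $\xi$. For $y'\in B_1$, the convex function
\[
 \zeta\mapsto\Psi(y',\zeta)-\Phi_0(\xi)-\pi\cdot(\zeta-\xi)
\]
is at most $e$ at $\xi$, and at least $-e$ on $\overline B_1(\xi)$. It is
therefore at least $-e(1+2|\zeta-\xi|)$ everywhere. Take
$\zeta=\nabla v(y')$ and integrate against $J_\delta(y-y')$. The linear term
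disappears, and we get
\[
 \Phi_0(\nabla w)\le J_\delta*\ell^2+e\bigl(1+2P+2J_\delta*|\nabla v|\bigr)
 \quad\text{in }B_{3/4}.
\]
Since $eP\le C\delta$, every measurable $S\subset B_{3/4}$ satisfies
\begin{equation}\label{eq:jensen}
 \int_S\Phi_0(\nabla w)\le\int_{S+B_\delta}\ell^2+C\delta.
\end{equation}

\medskip\noindent\textbf{The competitor.}
Choose a Lipschitz cutoff $\eta$ with $0\le\eta\le1$, $\eta=1$ on $B_r$,
$\eta=0$ outside $B_{r+\tau}$ and $|\nabla\eta|\le1/\tau$. Define $g=h$ in
$B_r$ and $g=\eta w+(1-\eta)v$ elsewhere. Using \eqref{eq:e}, the minimality
of $h$, \eqref{eq:jensen} and \eqref{eq:shell}, we find
\begin{equation}\label{eq:inner}
 \int_{B_r}\Psi(y,\nabla h)-C\delta\le\int_{B_r}\Phi(\nabla h) \le(1+\delta)\int_{B_r}\Phi_0(\nabla w)\le\int_{B_r}\ell^2+C\tau.
\end{equation}
On $S=B_{r+\tau}\setminus B_r$, convexity, \eqref{eq:doubling} and
\eqref{eq:e} give
\[
 \Psi(y,\nabla g)\le C\bigl(1+\Phi_0(\nabla w)+\ell^2+\tau^{-q}|w-v|^q\bigr).
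\]
Here $|w-v|\le\Theta$ and $\int_S|w-v|\le C\delta=C\tau^{q+1}$. Hence
$\int_S\Psi(y,\nabla g)\le C\tau$, by \eqref{eq:shell} and
\eqref{eq:jensen}. With $E(z):=\int_{B_{r+\tau}}\Psi(y,\nabla z)$, we have
shown that $E(g)\le E(v)+C\tau$.

\medskip\noindent\textbf{The midpoint.}
Take $\varphi=(g-v)/2$ in \eqref{eq:am}. Since $\nabla\varphi=0$ almost
everywhere on $\{\varphi=0\}$, it follows that
$E(v)\le(1+\omega)E((v+g)/2)$. By \eqref{eq:mid},
\[
 c_s\int_{B_r}\bigl(\ell-\Psi(y,\nabla h)^{1/2}\bigr)^2
 \le\frac{E(v)+E(g)}2-\frac{E(v)}{1+\omega}\le C\tau.
\]
Finally, $(\sqrt a-\sqrt b)^2\le|a-b|$ gives
$(\Psi(y,\nabla h)^{1/2}-\Phi(\nabla h)^{1/2})^2\le e+\delta\Phi(\nabla h)$.
By \eqref{eq:inner}, the integral of this over $B_r$ is at most $C\delta$.
The proposition follows.
\end{proof}

\subsection{The iteration estimate}\label{sec:iter}

We now state the estimate for autonomous equations. Its proof is independent
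of this section and occupies Section~\ref{sec:auto}.

\begin{theorem}\label{thm:auto}
Let $\Phi$ be regular and normalized with constant $\Lambda$. Let
$h\in C^\infty(B_1)$ satisfy $\dv D\Phi(\nabla h)=0$ and $\osc h\le\Theta$.
Then, for every $k\ge0$,
\[
 \sup_{B_{1/4}}\Phi(\nabla h)\le
 k+C\,\bigl|\{\Phi(\nabla h)>k\}\cap B_{1/2}\bigr|^{1/(2n+1)},
 \qquad C=C(n,s,\Lambda,\Theta).
\]
\end{theorem}

Combined with the comparison, it gives one step of the iteration. Put
$\theta=1/(2n+3)$.

\begin{corollary}\label{cor:step}
Under the hypotheses of Proposition~\ref{prop:comp}, let $\kappa\in[1,2]$
and $X=\int_{B_1}(\ell-\kappa)_+^2$. There is
$C_*=C_*(n,s,\Lambda,Q,\Theta)$ such that
\[
 8^n\int_{B_{1/8}}(\ell-\kappa')_+^2\le C_*\omega^\gamma,
 \qquad\text{where}\quad\kappa':=\kappa+C_*(X+\omega^\gamma)^\theta.
\]
\end{corollary}

\begin{proof}
Let $\Phi$ and $h$ be as in Proposition~\ref{prop:comp}. Put
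$\ell_h=\Phi(\nabla h)^{1/2}$ and $a=X+\omega^\gamma$. Then
$\int_{B_{1/2}}(\ell_h-\kappa)_+^2\le Ca$, so
\[
 \bigl|\{\ell_h>\kappa+a^\theta\}\cap B_{1/2}\bigr|
 \le Ca^{1-2\theta}=Ca^{(2n+1)\theta}.
\]
Apply Theorem~\ref{thm:auto} to $2h(\cdot/2)$ with $k=(\kappa+a^\theta)^2$.
It gives $\ell_h^2\le(\kappa+a^\theta)^2+Ca^\theta$ in $B_{1/8}$. As
$\kappa\ge1$, we get $\ell_h\le\kappa'$ there if $C_*$ is large. Thus
$(\ell-\kappa')_+\le|\ell-\ell_h|$ in $B_{1/8}$, and
Proposition~\ref{prop:comp} gives the claim.
\end{proof}

\subsection{Proof of the gradient estimate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Now $\Lambda$ is again the constant in (F2), with $q=\log_2\Lambda$ and
$R_0=2\sqrt n\Lambda$. We may assume $M>0$. Fix a Lebesgue point
$x_0\in B_{R/2}(x_*)$ of $F(\cdot,\nabla u)$, and write $\mu=\mu_{x_0}$. The
parameters $\eps\in(0,1)$ and $\rho\ge2\Lambda^2$ will be chosen below.

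\medskip\noindent\textbf{Rescaling.}
Put $k=\mu(\rho)$. By (F2), $k\ge\rho/\Lambda\ge2F(x_0,0)$. Let $A$ be given
by Lemma~\ref{lem:john} for $F(x_0,\cdot)$ at level $k$, so that
$\|A^{-1}\|\le R_0/\rho$. With $\lambda=M/\eps$, define
\[
 x(y)=x_0+\lambda A^{-T}y,\qquad v(y)=\frac{u(x(y))}\lambda,\qquad
 \Psi(y,\zeta)=\frac{F(x(y),A\zeta)}k.
\]
Then $|x(y)-x_0|\le d|y|$, where $d:=\lambda R_0/\rho$. We require
\begin{equation}\label{eq:req1}
 d\le R/4.
\end{equation}
It follows that $v$ is defined on $B_1$, that $\osc v\le\eps$, and that
$k\Psi(y,\nabla v)=F(x,\nabla u)$ at $x=x(y)$.

Given $\zeta\in\R^n$, put $\tau=2\Lambda(1+|\zeta|)^q$. Since
$\Psi(0,\cdot)\le1$ on $\overline B_1$, \eqref{eq:doubling} gives
$F(x_0,A\zeta)\le\tau k/2$. The function $\mu$ is convex with
$\mu(0)\le k/2$, so $\tau k/2\le\mu(\tau\rho)\le\Lambda\tau^qk$. We can
therefore use (F3) with $\tau\rho$ in place of $\rho$. This yields
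\begin{equation}\label{eq:omega0}
 |\Psi(y,\zeta)-\Psi(0,\zeta)|\le\omega_0|y|^\alpha(1+|\zeta|)^Q,
 \qquad \omega_0:=C_2(1+H)d^\alpha\rho^\beta,
\end{equation}
with $Q=q(q+1)$ and $C_2=C_2(\Lambda)\ge2$.

Assume $\omega_0(1+R_0)^Q\le1/8$. For $y\in B_1$, the function
$\Psi(y,\cdot)$ is then at most $2$ on $\overline B_1$, at most $5/8$ at the
origin, and at least $7/8$ on $\partial B_{R_0}$. By convexity it is
normalized with constant $4R_0$. Set
\[
 \Psi_j(y,\zeta)=\Psi(8^{-j}y,\zeta),\qquad v_j(y)=8^jv(8^{-j}y),\qquad
 \omega_j=8^{-j\alpha}\omega_0.
\]
Since $H(2d)^\alpha\le\omega_0$, each $(\Psi_j,v_j)$ is an $\omega_j$-pair
with constants $4R_0$ and $Q$. Write
$\ell_j=\Psi_j(\cdot,\nabla v_j)^{1/2}$. For these constants, take $C_0$
from Lemma~\ref{lem:osc} and put $\Theta=8C_0$. Then take $\eps_0\le1$,
$\gamma$ and $C_*$ from Lemma~\ref{lem:osc} and Corollary~\ref{cor:step}.
All of them depend only on $n,s,\Lambda$.

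\medskip\noindent\textbf{The first scale.}
We have $\Psi(y,0)\le\Lambda^2/\rho$, so convexity gives
$m(\eps)\le\Lambda^2/\rho+2\eps$. Apply Lemma~\ref{lem:cacc} to $v$, with
$\eps$ in place of $\Theta$ and $t=\operatorname{ess\,inf}v-\eps$. We obtain
\begin{equation}\label{eq:start}
 \int_{B_1}\ell_1^2\le C(n,\Lambda)(\eps+1/\rho),\qquad
 \osc_{B_1}v_1\le8\eps\le\Theta.
\end{equation}

\medskip\noindent\textbf{Induction.}
Define $\kappa_1=1$ and
\[
 X_j=\int_{B_1}(\ell_j-\kappa_j)_+^2,\qquad
 \kappa_{j+1}=\kappa_j+C_*(X_j+\omega_j^\gamma)^\theta.
\]
We claim that, if $X_1$ and $\omega_0$ are at most a sufficiently small
$\eps_1=\eps_1(n,s,\Lambda,\alpha)$, then for all $j\ge1$,
\begin{equation}\label{eq:ind}
 \kappa_j\le2,\qquad X_j\le\eps_0,\qquad\osc_{B_1}v_j\le\Theta.
\end{equation}
This holds for $j=1$. Suppose it holds up to $j$. Lemma~\ref{lem:osc} gives
$\osc_{B_1}v_{j+1}\le8C_0=\Theta$. Corollary~\ref{cor:step} gives
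$X_{i+1}\le C_*\omega_i^\gamma\le\eps_0$ for $1\le i\le j$. Consequently
\[
 \kappa_{j+1}-1\le C\Bigl(X_1^\theta+\sum_{i\ge1}\omega_i^{\gamma\theta}\Bigr)
 \le C\eps_1^{\gamma\theta}\le1.
\]
This proves \eqref{eq:ind}, and it shows that $X_j\to0$. Hence
\[
 \limsup_{j\to\infty}\frac1{|B_1|}\int_{B_1}\ell_j^2\le4.
\]
These averages are the averages of $F(\cdot,\nabla u)/k$ over homothetic
ellipsoids centred at $x_0$ and shrinking to it. Since $x_0$ is a Lebesgue
point,
\begin{equation}\label{eq:end}
 F(x_0,\nabla u(x_0))\le4\mu(\rho).
\end{equation}

\medskip\noindent\textbf{Choice of the parameters.}
By \eqref{eq:start}, we can fix $\eps$ and $\rho_0$, depending only on
$n,s,\Lambda,\alpha$, so that $X_1\le\eps_1$ for $\rho\ge\rho_0$. Condition
\eqref{eq:req1} then reads $\rho\ge CM/R$, and
$\omega_0=CM^\alpha\rho^{\beta-\alpha}$. If $\beta<\alpha$, all requirements
are met by
\[
 \rho=C\bigl(1+M/R+M^{\alpha/(\alpha-\beta)}\bigr).
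\]
If $\beta=\alpha$, they are met by $\rho=C(1+M/R)$ provided $M$ is small.
In both cases \eqref{eq:end} and \eqref{eq:doubling} give the stated
estimate. The Lipschitz conclusions follow from
$|\xi|\le\Lambda F(x,\xi)$ and the continuity of $F$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:model}]
The assertion is local, so we take $\Omega$ to be a small ball, and we
replace $F$ by $1+F$. If the functions $G_i\ge0$ are convex, then so is
$(\sum_iG_i^s)^{1/s}$. Thus (F1) holds in all four cases, with $s$ the
infimum of the exponents. Condition (F2) is immediate.

In cases (b) and (c), and in case (a) with constant exponents, (F3) holds
with $\beta=0$. In the general case (a), let $\alpha$ be a common H\"older
exponent, let $p_+=\max_i\sup p_i$, and suppose that every $p_i$ oscillates
by at most $\eta>0$ on $\Omega$. The mean value theorem gives
\[
 |F(x,\xi)-F(y,\xi)|\le C|x-y|^\alpha F(y,\xi)^{1+2\eta}.
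\]
Since $\mu_y(\rho)\le C\rho^{p_+}$ for $\rho\ge1$, (F3) holds with
$\beta=2\eta p_+$. This is less than $\alpha$ on a small ball. In case (d),
the conditions $F(y,\xi)\le\mu_y(\rho)$ and $\rho\ge1$ imply
$|\xi|\le C\rho$, and $\mu_y(\rho)\ge c\rho^p$. Thus (F3) holds with
$\beta=\bar p-p$.

It remains to absorb $f$. Let $S=\{\varphi\ne0\}$, and let $d$ be the
diameter of the support of $\varphi$. By Poincar\'e's inequality and (F2),
\[
 \Bigl|\int f\varphi\Bigr|\le d\|f\|_\infty\int_S|\nabla\varphi|
 \le\Lambda d\|f\|_\infty
 \int_S\bigl(F(x,\nabla u)+F(x,\nabla u+\nabla\varphi)\bigr).
\]
On a small ball, $u$ is therefore an almost minimizer, and
Theorem~\ref{thm:main} applies.

Finally, by mollification, a weak solution of \eqref{eq:model} may be tested
with any compactly supported $\varphi\in W^{1,1}$ such that
$\partial_i\varphi\in L^{p_i}$. By convexity it is a local minimizer in case
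(a), with coefficients $a_i/p_i$.
\end{proof}

\section{Proof of Theorem~\ref{thm:auto}}\label{sec:auto}

In this section $\Phi$ is regular and normalized with constant $\Lambda$,
and $h\in C^\infty(B_1)$ solves $\dv D\Phi(\nabla h)=0$. We write
\[
 L=\Phi(\nabla h),\qquad\sigma=D\Phi(\nabla h),\qquad
 V(k,r)=\{L>k\}\cap B_r.
\]
In the first two subsections we assume in addition that
\begin{equation}\label{eq:apriori}
 L\le L_0\quad\text{in }B_1,
\end{equation}
and constants depend only on $n,s,\Lambda,L_0$. The set $\{\Phi\le L_0\}$ is
bounded by normalization, and $\Phi$ is convex and bounded on bounded sets
by \eqref{eq:doubling}. Hence there is such a constant $C_1\ge1$ with
\begin{equation}\label{eq:C1}
 |\xi|\le C_1\quad\text{and}\quad|D\Phi(\xi)|\le C_1
 \qquad\text{whenever }\Phi(\xi)\le L_0.
\end{equation}
In particular, $|\nabla h|\le C_1$ and $|\sigma|\le C_1$.

\subsection{An energy estimate along the stress}

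\begin{lemma}\label{lem:stress}
For $k\ge0$ and $0<d<r\le1$,
\[
 \int_{V(k,r-d)}|\sigma\cdot\nabla L|\le\frac Cd\,|V(k,r)|.
\]
\end{lemma}

\begin{proof}
Put $a=D^2\Phi(\nabla h)$, and sum over repeated indices. We have
$\nabla L=D^2h\,\sigma$, $\partial_j\sigma_i=(aD^2h)_{ij}$ and
$\dv\sigma=0$. Therefore
\begin{equation}\label{eq:bochner}
 (a\nabla L)_i=\sigma_j\partial_j\sigma_i=\partial_j(\sigma_i\sigma_j),
 \qquad
 \dv(a\nabla L)=\operatorname{tr}\bigl((aD^2h)^2\bigr)\ge0.
\end{equation}
The trace is the squared norm of the symmetric matrix $a^{1/2}D^2h\,a^{1/2}$.
The second identity is the flat Bochner formula familiar from Finsler
geometry \cite{OS}. Convexity of $\Phi^{1/s}$ means that
$a\ge(1-1/s)\,\sigma\otimes\sigma/L$, and so
\[
 a\nabla L\cdot\nabla L\ge c\,(\sigma\cdot\nabla L)^2.
\]
Choose $\eta\in C_c^\infty(B_r)$ with $0\le\eta\le1$, $\eta=1$ on $B_{r-d}$
and $|\nabla\eta|^2+|D^2\eta|\le C/d^2$. Test the inequality in
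\eqref{eq:bochner} with $\eta^2(L-k)_+$. We have no upper bound for $a$, so
we remove it from the cutoff term by the first identity in
\eqref{eq:bochner} and a further integration by parts:
\begin{align*}
 c\int_{\{L>k\}}\eta^2(\sigma\cdot\nabla L)^2
 &\le-\int(L-k)_+\,\partial_j(\sigma_i\sigma_j)\,\partial_i(\eta^2)\\
 &=\int_{\{L>k\}}\Bigl(2\eta(\sigma\cdot\nabla L)(\sigma\cdot\nabla\eta)
   +(L-k)\,\sigma_i\sigma_j\,\partial_{ij}(\eta^2)\Bigr).
\end{align*}
Young's inequality, \eqref{eq:apriori} and \eqref{eq:C1} give
\[
 \int_{V(k,r-d)}(\sigma\cdot\nabla L)^2\le Cd^{-2}|V(k,r)|.
\]
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{Flow lines and superlevel sets}

\begin{lemma}\label{lem:flow}
Let $k\ge\min\Phi$, $0<\delta\le1$ and $0<2d<r\le1$. Then
\[
 |V(k+2\delta,r-2d)|\le\frac C{d\,\delta^{2+1/n}}\,|V(k,r)|^{1+1/n}.
\]
\end{lemma}

\begin{proof}
We may assume $|V(k,r)|>0$, so that $k<L_0$. The set $K=\{\Phi\le k\}$ is
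nonempty and compact. Let $S_K(z)=\max_{\xi\in K}\xi\cdot z$ be its support
function. Let $\chi_t$ be the flow of $\sigma$. If $x\in B_{r-2d}$ and
$0\le t\le d/2C_1$, then $\chi_t(x)$ is defined and lies in $B_{r-d}$. The
flow preserves Lebesgue measure, because $\dv\sigma=0$.

\medskip\noindent\textbf{An arc above the level forces volume.}
Suppose that $x\in B_{r-2d}$, $0<T\le d/2C_1$, and
\begin{equation}\label{eq:arc}
 L(\chi_t(x))>k+\delta\qquad\text{for all }t\in[0,T].
\end{equation}
For $\xi\in K$, convexity of $\Phi$ gives
$\sigma\cdot(\nabla h-\xi)\ge L-\Phi(\xi)>\delta$ along this arc. Integrate
in $t$ and maximize over $\xi$. With $z=\chi_T(x)-x$, we obtain
\[
 h(x+z)-h(x)\ge S_K(z)+\delta T,\qquad|z|\le C_1T.
\]
Put $b=\delta T/4C_1\le d/8$. For $x'\in B_b(x)$, the segment from $x'$ to
$x'+z$ lies in $B_r$. Since $|\nabla h|\le C_1$,
\[
 h(x'+z)-h(x')\ge S_K(z)+\delta T/2.
\]
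On the other hand, $\nabla h\cdot z\le S_K(z)$ wherever $L\le k$, and
$\nabla h\cdot z\le S_K(z)+2C_1|z|$ everywhere. Hence
\[
 \frac{\delta T}2\le2C_1^2T\int_0^1\mathbf 1_{V(k,r)}(x'+tz)\di t.
\]
Integrating over $x'\in B_b(x)$ gives
\begin{equation}\label{eq:volume}
 |V(k,r)|\ge\frac{\delta|B_b|}{4C_1^2}=c_1\delta^{n+1}T^n,
\end{equation}
where $c_1>0$ depends only on $n$ and $C_1$.

\medskip\noindent\textbf{Conclusion.}
Define $T>0$ by $c_1\delta^{n+1}T^n=2|V(k,r)|$. It is enough to prove
\begin{equation}\label{eq:goal}
 \delta\,|V(k+2\delta,r-2d)|\le\frac{CT}d\,|V(k,r)|.
\end{equation}
This is trivial if $T>d/2C_1$. Otherwise, let $x\in V(k+2\delta,r-2d)$. By
the choice of $T$, \eqref{eq:volume} fails, and so \eqref{eq:arc} fails.
Thus $L$ falls from above $k+2\delta$ to $k+\delta$ along the flow line of
$x$ by time $T$. It follows that
\[
 \delta\le\int_0^T
 \bigl(\mathbf 1_{V(k,r-d)}\,|\sigma\cdot\nabla L|\bigr)(\chi_t(x))\di t.
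\]
Integrate in $x$ and use that $\chi_t$ is injective and preserves measure:
\[
 \delta\,|V(k+2\delta,r-2d)|\le T\int_{V(k,r-d)}|\sigma\cdot\nabla L|.
\]
Lemma~\ref{lem:stress} now gives \eqref{eq:goal}.
\end{proof}

\begin{proposition}\label{prop:level}
Under \eqref{eq:apriori}, for every $k\ge0$,
\[
 \sup_{B_{1/2}}L\le k+C|V(k,1)|^{1/(2n+1)},\qquad C=C(n,s,\Lambda,L_0).
\]
\end{proposition}

\begin{proof}
If $k<\min\Phi$, then $V(k,1)=B_1$ and the claim follows from
\eqref{eq:apriori}. Otherwise, for $\delta_0\in(0,1]$, set
\[
 Y_i=\bigl|V\bigl(k+\delta_0(1-2^{-i}),\ \tfrac12+2^{-i-1}\bigr)\bigr|.
\]
Lemma~\ref{lem:flow} gives $Y_{i+1}\le C16^i\delta_0^{-2-1/n}Y_i^{1+1/n}$.
By \eqref{eq:fast}, there is $c_2>0$ such that $Y_0\le c_2\delta_0^{2n+1}$
implies $Y_i\to0$, and hence $L\le k+\delta_0$ in $B_{1/2}$. This proves the
claim when $Y_0\le c_2$. When $Y_0>c_2$, it again follows from
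\eqref{eq:apriori}.
\end{proof}

\subsection{Removal of the a priori bound}

\begin{proof}[Proof of Theorem~\ref{thm:auto}]
It suffices to show that $L\le k_0$ in $B_{1/2}$ for some
$k_0=k_0(n,s,\Lambda,\Theta)$. The theorem then follows by applying
Proposition~\ref{prop:level} to $2h(\cdot/2)$. We use the standard point
selection argument; compare \cite{PQS}.

By \eqref{eq:doubling}, there is $c=c(\Lambda)>0$ such that
$\{\Phi\le k/2\}$ contains the closed ball of radius $ck^{1/q}$ about the
origin whenever $k\ge4\Lambda^2$. Let $\lambda\ge1$ be a constant to be
fixed, and put $N=\lambda R_0/c$, where $R_0=2\sqrt n\Lambda$. Choose
$k_0\ge4\Lambda^2+\lambda$ so large that
\[
 N\sum_{i\ge0}(2^ik_0)^{-1/q}<\tfrac14.
\]
Suppose that $L(x_0)>k_0$ for some $x_0\in B_{1/2}$. Given $x_i$, choose, if
possible, a point $x_{i+1}$ with
\[
 |x_{i+1}-x_i|<NL(x_i)^{-1/q},\qquad L(x_{i+1})>2L(x_i).
\]
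All the balls involved lie in $B_{3/4}$, where $L$ is bounded, so the process
stops. Its last point $\bar x$ satisfies
\[
 k:=L(\bar x)>k_0,\qquad L\le2k\quad\text{in }B_{Nk^{-1/q}}(\bar x).
\]

Apply Lemma~\ref{lem:john} at level $k/2$. The resulting matrix satisfies
$\lambda\|A^{-1}\|\le Nk^{-1/q}$. Define, for $y\in B_1$,
\[
 \widetilde\Phi(\zeta)=\frac{2\Phi(A\zeta)}k,\qquad
 \widetilde h(y)=\frac{h(\bar x+\lambda A^{-T}y)-h(\bar x)}\lambda.
\]
Then $\widetilde\Phi$ is regular and normalized with constant $2R_0$, and
$\widetilde h$ solves the corresponding equation. Denote its energy density
and stress by $\widetilde L$ and $\widetilde\sigma$. We have
\[
 \widetilde L(0)=2,\qquad\widetilde L\le4,\qquad
 |\widetilde h|\le\Theta/\lambda,\qquad
 \widetilde\Phi(0)\le2\Lambda/\lambda,
\]
and $|\widetilde\sigma|\le C(n,\Lambda)$ as in \eqref{eq:C1}. Convexity
gives
$\widetilde L\le\widetilde\Phi(0)+\widetilde\sigma\cdot\nabla\widetilde h$.
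Let $\eta\in C_c^\infty(B_1)$ be a fixed nonnegative cutoff equal to one on
$B_{1/2}$. Since $\dv\widetilde\sigma=0$,
\[
 \bigl|\{\widetilde L>1\}\cap B_{1/2}\bigr|\le\int\eta\widetilde L
 \le\widetilde\Phi(0)\int\eta
 -\int\widetilde h\,\widetilde\sigma\cdot\nabla\eta
 \le\frac{C(1+\Theta)}\lambda.
\]
Now apply Proposition~\ref{prop:level} to $2\widetilde h(\cdot/2)$, at level
$1$ and with $L_0=4$:
\[
 2=\widetilde L(0)\le
 1+C(n,s,\Lambda)\Bigl(\frac{1+\Theta}\lambda\Bigr)^{1/(2n+1)}.
\]
This is false for a sufficiently large $\lambda=\lambda(n,s,\Lambda,\Theta)$.
With this $\lambda$ and the corresponding $k_0$, we conclude that $L\le k_0$
in $B_{1/2}$.
\end{proof}

\end{document}
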